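\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Pts}{\mathcal{P}}
\newcommand{\PP}{\mathbb{P}}

\title[A Szemer\'edi--Trotter constant below two]{A Szemer\'edi--Trotter Constant Below Two in Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Finding the best constant in the Szemer\'edi--Trotter theorem is a long-standing problem of incidence geometry. In the real plane it was known to lie between about $1.27$ and about $2.4$. We lower the upper bound to $4/\sqrt[3]{9}<1.924$ by an algebraic method. More precisely, $m$ points and $n$ lines over any field of characteristic zero have at most $\frac{4}{\sqrt[3]{9}}(mn)^{2/3}+m+n$ incidences. The proof rests on a family of Hirzebruch-type inequalities for the multiple points of a line arrangement. The exact value of the constant remains open.
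\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field. By a \emph{line arrangement} we mean a finite set $\A=\{L_1,\dots,L_n\}$ of distinct lines in $\PP^2_K$. The \emph{multiplicity} $r_P$ of a point $P$ is the number of lines of $\A$ containing it. If $\Pts$ is a set of $m$ points, then $I(\Pts,\A)=\sum_{P\in\Pts}r_P$ is the number of \emph{incidences} between $\Pts$ and $\A$. The \emph{Szemer\'edi--Trotter constant} $c(K)$ is the infimum of the numbers $c$ such that
\[
I(\Pts,\A)\le c\,(mn)^{2/3}+m+n
\]
for all $\Pts$ and $\A$ in $\PP^2_K$.

The fundamental result of the subject is the theorem of Szemer\'edi and Trotter \cite{ST}, which gives a bound of this order in the real plane. Their constant was enormous. Sz\'ekely \cite{Sz} deduced the theorem from the crossing lemma for graphs, and sharper crossing lemmas then gave $c(\mathbb R)\le 2.57$ (Pach and G.~T\'oth \cite{PT}), $c(\mathbb R)\le 2.5$ (Pach, Radoi\v ci\'c, Tardos and G.~T\'oth \cite{PRTT}) and $c(\mathbb R)\le 2.44$ (Ackerman \cite{Ac}). The later crossing lemma of B\"ungener and Kaufmann \cite{BK} corresponds to a value of about $2.40$. In the other direction, Balko, Sheffer and Tang \cite{BST} obtained a lower bound of about $1.27$ from grids.

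Crossing numbers are not available over other fields. The complex case of the theorem was proved by C.~D.~T\'oth \cite{To} and by Zahl \cite{Za}. Recently Lewko \cite{Le} and Miao and Xie \cite{MX} found algebraic proofs, which also apply in positive characteristic with an additional term. A very short proof is given in \cite{Two}.

It is then natural to ask how small $c(\mathbb R)$ and $c(\mathbb C)$ really are.

We prove that
\[
c(K)\le \Big(\frac{64}{9}\Big)^{1/3}<1.924
\]
for every field $K$ of characteristic zero (Theorem \ref{thm:main}). This is new already for $K=\mathbb R$. It does not determine the constant, since a gap to the lower bound remains. The main step is an inequality for the multiplicities $r_P$ (Theorem \ref{thm:ineq}). It is of the same kind as those of Hirzebruch \cite{Hi} and Langer \cite{La}, but it has a parameter which can be tuned to points of large multiplicity.

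We lift each line to three-space by recording its slope, and interpolate to high order along the lifted lines. The interpolation matrix depends on one variable, and each point of high multiplicity makes a large contribution to its cokernel. Several ideas come from earlier work. Prescribing vanishing along the lines and comparing a polynomial with a derivative of it is also the approach of Lewko \cite{Le}. Bounding the multiplicities of a moving curve by differentiating its equation is due to Ein and Lazarsfeld \cite{EL} and Xu \cite{Xu}. In the lowest order, our interpolation problem describes the logarithmic vector fields of $\A$ along a general line, as in \cite{FV,CHMN}, and our estimate is modelled on Bogomolov's inequality for that bundle.

Section 2 sets up the interpolation problem and proves the inequality for multiplicities. Section 3 deduces the incidence bound and applies it to rich points. Section 4 examines an example in positive characteristic, which shows where the hypothesis on the field is needed.

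\section{Lifted line arrangements}

In this section and the next, $K$ has characteristic zero. Extending the field does not change incidences, so we assume that $K$ is algebraically closed. A line $L$ is a point $L^*$ of the dual plane, and a point $P$ is a line $P^*$ of the dual plane. We write $t_+=\max(t,0)$.

\begin{Def}
The \emph{concentration} of $\A$ is
\[
\gamma(\A)=\sup_{\Gamma}\ \frac{1}{\deg\Gamma}\sum_{i=1}^n\operatorname{mult}_{L_i^*}\Gamma,
\]
where $\Gamma$ runs over the irreducible curves of the dual plane. A pair $(\sigma,\kappa)$ of positive rational numbers is \emph{admissible} for $\A$ if
\begin{enumerate}
\item $\sqrt\kappa-1>\kappa\sigma/4$, and
\item $\gamma(\A)<\kappa\sigma n/2$.
\end{enumerate}
\end{Def}

The concentration is the reciprocal of the Seshadri constant of the points $L_i^*$. Condition (1) implies $\kappa>1$. It also implies $\sigma<1$, because $\sqrt\kappa-1\le\kappa/4$.

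\begin{eg}[Tangents to a conic]
Let $\A$ consist of $n\ge4$ tangents to a smooth conic. The dual conic contains all the points $L_i^*$. By B\'ezout's theorem, every other irreducible curve gives a ratio of at most $2$. Hence $\gamma(\A)=n/2$.
\end{eg}

An arrangement with many incidences on each line has small concentration.

\begin{lemma}\label{lem:conc}
Let $\Pts$ be a set of $m$ points and let $r>1$ be a real number. If every line of $\A$ contains at least $r$ points of $\Pts$, then $\gamma(\A)\le m/(r-1)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be an irreducible curve with multiplicity $\mu_i$ at $L_i^*$. For each $P\in\Pts$ with $P^*\ne\Gamma$, B\'ezout's theorem gives $\sum_{L_i\ni P}\mu_i\le\deg\Gamma$. At most one point of $\Pts$ is excluded. Summing over the others, we get $(r-1)\sum_i\mu_i\le m\deg\Gamma$.
\end{proof}

Choose general affine coordinates. Then all intersection points of $\A$ are affine, and $L_i$ has an equation $y=a_ix+b_i$, with distinct slopes $a_i$. Let $R=K[x,y,p]$. The \emph{lift} of $L_i$ is the line in three-space with ideal
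\[
J_i=(y-a_ix-b_i,\ p-a_i)\subset R.
\]

Let $\Omega$ be an algebraic closure of $K(x)$. Over $\Omega$, the lifts become $n$ distinct points $q_i=(a_ix+b_i,\,a_i)$ of the $(y,p)$-plane. We regard this plane as an open subset of $\PP^1_\Omega\times\PP^1_\Omega$. Let $A$ and $B$ be the classes of the curves $y=\text{const}$ and $p=\text{const}$, so that $A^2=B^2=0$ and $A\cdot B=1$. A polynomial of degree $e$ in $y$ and degree $f$ in $p$ defines a curve of class $eA+fB$.

\begin{lemma}\label{lem:curves}
Let $G\in\Omega[y,p]$ be irreducible, of degree $e$ in $y$ and degree $f$ in $p$. Let $\mu_i$ be its multiplicity at $q_i$. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] $\sum_i\mu_i^2\le e(2f+1)$;
\item[(b)] $f\ge1$ and $\sum_i\mu_i\le\gamma(\A)f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since the characteristic is zero, $\partial/\partial x$ extends uniquely to a derivation of $\Omega$, and its field of constants is $K$. Consider the derivation
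\[
D=\frac{\partial}{\partial x}+p\frac{\partial}{\partial y}
\]
of $\Omega[y,p]$. We have $D(y-a_ix-b_i)=p-a_i$ and $D(p-a_i)=0$. Thus $D$ preserves the maximal ideal of $q_i$, and hence all its powers. So $DG$ vanishes to order at least $\mu_i$ at $q_i$. It has degree at most $e$ in $y$ and at most $f+1$ in $p$. If $G$ does not divide $DG$, then
\[
\sum_i\mu_i^2\le(eA+fB)\cdot\big(eA+(f+1)B\big)=e(2f+1).
\]

Assume now that $G$ divides $DG$. Put $z=y-px$ and write $G=H(p,z)$. The assumption is unaffected if we multiply $G$ by an element of $\Omega^*$, so we may suppose that some coefficient of $H$ is $1$. Since $Dp=Dz=0$, we have $DG=H'(p,z)$, where $H'$ is obtained by differentiating the coefficients of $H$. Now $H$ divides $H'$ and $\deg H'\le\deg H$, so $H'$ is a scalar multiple of $H$. The coefficient equal to $1$ shows that the scalar is zero. Therefore $H$ has coefficients in $K$.

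The equation $H(a,b)=0$ thus defines an irreducible curve $\Gamma$ in the dual plane, where $(a,b)$ stands for the line $y=ax+b$. At $q_i$ we have $(p,z)=(a_i,b_i)$, so $\Gamma$ has multiplicity $\mu_i$ at $L_i^*$. Let $h=\deg\Gamma$ and let $H_h$ be the leading form of $H$. The coefficient of $p^h$ in $G$ is $H_h(1,-x)$, which is nonzero because $x$ is transcendental over $K$. Hence $f=h$, and (b) follows from the definition of $\gamma(\A)$.
\end{proof}

We will use the following standard facts.

\begin{thm}[{\cite[V.1.10, II.7.6 and III.5.2]{Ha}}]\label{thm:nakai}
Let $N$ be a divisor on a smooth projective surface $Y$ over an algebraically closed field. If $N^2>0$ and $N\cdot C>0$ for every irreducible curve $C\subset Y$, then $N$ is ample. If $N$ is ample, then $H^1(Y,\mathcal O_Y(kN))=0$ for all sufficiently large and divisible $k$.
\end{thm}

For positive integers $d$, $k$ and $s$, let $V_{d,k}\subset R$ be the free $K[x]$-module with basis $y^\alpha p^\beta$, where $0\le\alpha\le d$ and $0\le\beta\le k$. Reduction modulo the ideals $J_i^s$ gives a $K[x]$-linear map
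\[
\varphi\colon V_{d,k}\longrightarrow W_s=\bigoplus_{i=1}^nR/J_i^s .
\]
The $K[x]$-module $R/J_i^s$ is free, with basis the monomials of degree less than $s$ in $y-a_ix-b_i$ and $p-a_i$. So $W_s$ is free of rank $ns(s+1)/2$.

\begin{prop}\label{prop:surj}
Let $(\sigma,\kappa)$ be admissible for $\A$, and put $\delta=\kappa\sigma^2n/2$. Let $k$ be sufficiently large and divisible, and let $s=\sigma k$ and $d=\delta k$. Then $\varphi\otimes K(x)$ is surjective.
\end{prop}

\begin{proof}
Let $Y$ be the blow-up of $\PP^1_\Omega\times\PP^1_\Omega$ at $q_1,\dots,q_n$, with exceptional curves $E_i$. We claim that the $\mathbb Q$-divisor
\[
N=\delta A+B-\sigma\sum_iE_i
\]
is ample.

We have $N^2=2\delta-n\sigma^2=(\kappa-1)\sigma^2n>0$ and $N\cdot E_i=\sigma>0$. A curve of $\PP^1_\Omega\times\PP^1_\Omega$ which misses all the $q_i$ also has positive intersection with $N$. Every other irreducible curve $C\subset Y$ is the strict transform of a curve $G=0$ as in Lemma \ref{lem:curves}, with $\sum_i\mu_i>0$. For such a curve,
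\[
N\cdot C=\delta f+e-\sigma\sum_i\mu_i .
\]
In case (b) of the lemma, $N\cdot C\ge(\delta-\sigma\gamma(\A))f$, which is positive by condition (2).

In case (a), put $g=2f+1$ and $v=\frac1n\sum_i\mu_i>0$. We have $\sum_i\mu_i^2\ge nv$ because the $\mu_i$ are integers, and $\sum_i\mu_i^2\ge nv^2$ by the Cauchy--Schwarz inequality. Hence $e\ge n\max(v,v^2)/g$, and $N\cdot C\ge nT(v)$, where
\[
T(v)=\frac{\kappa\sigma^2(g-1)}4+\frac{\max(v,v^2)}g-\sigma v .
\]
Suppose that $v\ge1$. Since $\kappa\sigma^2g/4+v^2/g\ge\sqrt\kappa\,\sigma v$, condition (1) gives
\[
T(v)\ge(\sqrt\kappa-1)\sigma v-\frac{\kappa\sigma^2}4\ge\sigma\Big(\sqrt\kappa-1-\frac{\kappa\sigma}4\Big)>0 .
\]
If $0<v<1$, then $T(v)\ge vT(1)>0$, because $g\ge1$. The claim now follows from Theorem \ref{thm:nakai}.

By the same theorem, $H^1(Y,\mathcal O_Y(kN))=0$. Let $Z$ be the subscheme of $\PP^1_\Omega\times\PP^1_\Omega$ defined by the $s$-th powers of the maximal ideals of the $q_i$. The direct image of $\mathcal O_Y(kN)$ is $\mathcal I_Z(dA+kB)$, so the Leray spectral sequence gives $H^1(\mathcal I_Z(dA+kB))=0$. Thus the restriction of sections of $\mathcal O(dA+kB)$ to $Z$ is surjective. This restriction map is $\varphi\otimes\Omega$, and the proposition follows.
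\end{proof}

Let $R_{\le k}\subset R$ consist of the polynomials of degree at most $k$ in $p$. Let $Q_{k,s}$ be the cokernel of the reduction map $R_{\le k}\to W_s$. It is a $K[x,y]$-module. We estimate its dimension over $K$ from both sides.

\begin{lemma}\label{lem:upper}
If $\varphi\otimes K(x)$ is surjective, then
\[
\dim_KQ_{k,s}\le\frac{n\,s(s+1)\,d}{4}.
\]
\end{lemma}

\begin{proof}
Order the basis $y^\alpha p^\beta$ of $V_{d,k}$ lexicographically by $(\alpha,\beta)$. Call a basis element \emph{standard} if its image is not in the $K(x)$-span of the images of the earlier ones. The images of the standard monomials form a basis of $W_s\otimes K(x)$, so there are $ns(s+1)/2$ of them.

Suppose that $y^\alpha p^\beta$ is not standard and $\alpha<d$. Multiplying the corresponding relation by $y$, we see that $y^{\alpha+1}p^\beta$ is not standard either. So, for each $\beta$, the exponents $\alpha$ of the standard monomials form an initial segment of $\{0,1,\dots,d\}$. In particular, the average of $\alpha$ over all standard monomials is at most $d/2$.

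Write $y=(y-a_ix-b_i)+(a_ix+b_i)$. This shows that the coordinates of $\varphi(y^\alpha p^\beta)$ in our basis of $W_s$ have degree at most $\alpha$ in $x$. The columns of the standard monomials therefore form a square matrix over $K[x]$ whose determinant is nonzero and has degree at most $\frac{ns(s+1)}2\cdot\frac d2$. The cokernel of this matrix has $K$-dimension equal to the degree of the determinant, and $Q_{k,s}$ is a quotient of that cokernel.
\end{proof}

\begin{lemma}\label{lem:lower}
Assume that $s\le k$ and that $Q_{k,s}$ has finite dimension. Then
\[
\dim_KQ_{k,s}\ge\sum_{P:\ r_P\ge2}\frac{(r_Ps-k-1)_+^3}{6(r_P-1)} .
\]
\end{lemma}

\begin{proof}
Let $P$ be a point of multiplicity $r\ge2$. Let $M_P$ be the cokernel of
\[
R_{\le k}\longrightarrow\bigoplus_{L_i\ni P}R/J_i^s .
\]
It is a quotient of $Q_{k,s}$. Translate $x$ and $y$ so that $P$ is the origin, and grade $R$ by $\deg x=\deg y=1$ and $\deg p=0$. The ideals $J_i$ with $P\in L_i$ are then homogeneous. So $M_P$ is a graded $K[x,y]$-module of finite dimension, and a power of the maximal ideal of $P$ annihilates it. By the Chinese remainder theorem, $Q_{k,s}$ maps onto $\bigoplus_PM_P$. It is therefore enough to bound each $\dim M_P$.

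Put $z=y-px$. Then $R=K[x,z,p]$, and $J_i=(z,\,p-a_i)$ for every line through $P$. Fix a degree $l\ge0$ and an integer $j$ with $0\le j\le\min(l+1,s)$. The degree $l$ part of $R/(J_i^s+(z^j))$ has the basis
\[
x^{l-w}z^w(p-a_i)^\beta,\qquad 0\le w<j,\quad 0\le\beta<s-w .
\]
The direct sum of these spaces over the $r$ lines through $P$ has dimension $\sum_{w=0}^{j-1}r(s-w)$.

The degree $l$ part of $R_{\le k}$ has dimension $(l+1)(k+1)$. It contains the product of $z^j$ with the degree $l-j$ part of $R_{\le k-j}$. This subspace has dimension $(l+1-j)(k+1-j)$, and it maps to zero in the direct sum. So the image has dimension at most
\[
(l+1)(k+1)-(l+1-j)(k+1-j)=\sum_{w=0}^{j-1}(l+k+1-2w).
\]
Consequently
\begin{equation}\label{eq:local}
\dim(M_P)_l\ \ge\ \sum_{w=0}^{j-1}\big(rs-k-1-(l-w)-(r-1)w\big).
\end{equation}

For fixed $l$, the summand does not increase with $w$, because $r\ge2$. If it is positive and $w\le l$, then $(r-1)w<rs-k\le(r-1)s$, so $w<s$. We may therefore choose $j$ so that \eqref{eq:local} contains exactly the positive summands with $w\le l$. Summing over $l$ and putting $\nu=l-w$, we obtain
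\begin{align*}
\dim M_P&\ge\sum_{\nu,w\ge0}\big(rs-k-1-\nu-(r-1)w\big)_+\\
&\ge\int_0^\infty\!\!\int_0^\infty\big(rs-k-1-\nu-(r-1)w\big)_+\,d\nu\,dw=\frac{(rs-k-1)_+^3}{6(r-1)} .
\end{align*}
The second inequality holds because the integrand does not increase in either variable.
\end{proof}

Comparing the two estimates gives the inequality for multiplicities.

\begin{thm}\label{thm:ineq}
Let $\A$ be an arrangement of $n$ lines, and let $(\sigma,\kappa)$ be admissible for $\A$. Then
\[
\sum_{P:\ r_P\ge2}\frac{(\sigma r_P-1)_+^3}{r_P-1}\le\frac34\,\kappa\,\sigma^4n^2 .
\]
\end{thm}

\begin{proof}
Take $k$, $s$ and $d$ as in Proposition \ref{prop:surj}. We have $s\le k$, since $\sigma<1$. Lemmas \ref{lem:upper} and \ref{lem:lower} give
\[
\sum_{P:\ r_P\ge2}\frac{(r_P\sigma k-k-1)_+^3}{6(r_P-1)}\le\frac{n\,\sigma k(\sigma k+1)\,\delta k}4 .
\]
Divide by $k^3$, let $k\to\infty$, and substitute $\delta=\kappa\sigma^2n/2$.
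\end{proof}

\section{Incidences of $m$ points and $n$ lines}

Let $\Pts$ be a set of $m\ge1$ points and let $\A$ be an arrangement of $n\ge1$ lines. Write
\[
I=I(\Pts,\A),\qquad \rho=\frac Im,\qquad\rho^*=\frac In,\qquad c_0=\Big(\frac{64}9\Big)^{1/3}.
\]
Our aim is the inequality
\begin{equation}\label{eq:ST}
I\le c_0(mn)^{2/3}+m+n .
\end{equation}
We distinguish two cases according to the size of $\min(\rho,\rho^*)$. For the first we only need the familiar count of pairs of lines.

\begin{lemma}\label{lem:pairs}
We have $m\rho(\rho-1)\le n(n-1)$.
\end{lemma}

\begin{proof}
Two lines have only one common point, so $\sum_{P\in\Pts}r_P(r_P-1)\le n(n-1)$. The function $r(r-1)$ is convex, and $\rho$ is the average of $r_P$ over $\Pts$.
\end{proof}

\subsection{$\min(\rho,\rho^*)\le9$}

\begin{prop}\label{prop:small}
If $\min(\rho,\rho^*)\le9$, then \eqref{eq:ST} holds.
\end{prop}

\begin{proof}
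Projective duality exchanges $m$ with $n$ and $\rho$ with $\rho^*$. So we may assume that $\rho\le9$. If $\rho\le1$, then $I\le m$. Otherwise $(\rho-1)^2/\rho\le64/9$, since this function increases for $\rho\ge1$. By Lemma \ref{lem:pairs},
\[
(I-m)^3=m^2\cdot m\rho(\rho-1)\cdot\frac{(\rho-1)^2}{\rho}\le\frac{64}9m^2n^2 .\qedhere
\]
\end{proof}

\subsection{$\min(\rho,\rho^*)>9$}

In this case we first assume that no line has too few incidences.

\begin{prop}\label{prop:large}
Assume that $\min(\rho,\rho^*)>9$, and put $X=I-m-n$. If every line of $\A$ contains at least $1+\frac{2X}{3n}$ points of $\Pts$, then \eqref{eq:ST} holds.
\end{prop}

\begin{proof}
We claim that the pair of rational numbers
\[
\sigma=\frac4\rho,\qquad\kappa=\Big(\frac\rho{\rho-1}\Big)^4
\]
is admissible for $\A$. Condition (1) reads
\[
\frac{2\rho-1}{(\rho-1)^2}>\frac{\rho^3}{(\rho-1)^4},
\]
that is, $(2-\rho^{-1})(1-\rho^{-1})^2>1$. For $\rho>9$ the left side of the last inequality exceeds $\frac{17}9\cdot\frac{64}{81}>1$.

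Both $m$ and $n$ are less than $I/9$, so $X>7I/9$. By Lemma \ref{lem:conc},
\[
\gamma(\A)\le\frac{3mn}{2X}<\frac{27n}{14\rho}<\frac{2n}\rho=\frac{\sigma n}2<\frac{\kappa\sigma n}2 .
\]
This is condition (2), and the claim is proved.

Define $\psi(r)=(\sigma r-1)^3/(r-1)$ for $r\ge1/\sigma$, and $\psi(r)=0$ for $r<1/\sigma$. Put $w=\sigma r-1$ and $b=1-\sigma>0$. For $w\ge0$ we have $\psi=\sigma w^3/(w+b)$, and
\[
\frac{d^2}{dw^2}\,\frac{w^3}{w+b}=\frac{2w(w^2+3bw+3b^2)}{(w+b)^3}\ge0 .
\]
Since $\psi$ and its first derivative vanish at $w=0$, the function $\psi$ is convex on $\mathbb R$. It vanishes at $r=0$ and at $r=1$. So Jensen's inequality and Theorem \ref{thm:ineq} give
\[
\frac{27m}{\rho-1}=m\,\psi(\rho)\le\sum_{P\in\Pts}\psi(r_P)\le\frac34\,\kappa\sigma^4n^2=\frac{192\,n^2}{(\rho-1)^4}.
\]
Hence $(I-m)^3=m^3(\rho-1)^3\le\frac{64}9m^2n^2$.
\end{proof}

\subsection{The incidence bound and applications}

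It remains to remove the lines with few incidences, which we do by induction.

\begin{thm}\label{thm:main}
Let $K$ be a field of characteristic zero. For every set $\Pts$ of $m$ points and every arrangement $\A$ of $n$ lines in $\PP^2_K$,
\[
I(\Pts,\A)\le\frac4{\sqrt[3]9}\,(mn)^{2/3}+m+n .
\]
In particular, $c(\mathbb R)\le c(\mathbb C)<1.924$.
\end{thm}

\begin{proof}
The statement is trivial if $m=0$ or $n=0$. Suppose that it fails, and take a counterexample with $n$ minimal. Then $X=I-m-n>c_0(mn)^{2/3}$. By Proposition \ref{prop:small}, we have $\min(\rho,\rho^*)>9$.

Let $L\in\A$ contain exactly $r$ points of $\Pts$. The theorem holds for $\Pts$ and $\A\setminus\{L\}$, so
\[
X-(r-1)\le c_0(mn)^{2/3}\Big(1-\frac1n\Big)^{2/3}\le X\Big(1-\frac2{3n}\Big).
\]
Thus $r\ge1+\frac{2X}{3n}$ for every line of $\A$. Proposition \ref{prop:large} now shows that \eqref{eq:ST} holds, a contradiction.
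\end{proof}

As an application we bound the number of points of high multiplicity, with no assumption on the concentration.

\begin{cor}
Let $\A$ be an arrangement of $n$ lines over a field of characteristic zero, and let $r\ge2$. The number $t$ of points of multiplicity at least $r$ satisfies
\[
t\le\frac{64}9\cdot\frac{n^2}{(r-1)^3}+\frac{3n}{r-1}.
\]
Dually, the same bound holds for the number of lines containing at least $r$ of $n$ given points.
\end{cor}

\begin{proof}
Theorem \ref{thm:main} gives $t(r-1)\le c_0(tn)^{2/3}+n$. By the inequality of arithmetic and geometric means,
\[
c_0(tn)^{2/3}=\big(t(r-1)\big)^{2/3}\Big(\frac{c_0^3n^2}{(r-1)^2}\Big)^{1/3}\le\frac23\,t(r-1)+\frac13\cdot\frac{c_0^3n^2}{(r-1)^2}.
\]
Solving for $t$ gives the bound.
\end{proof}

\section{Positive characteristic: an example}

The characteristic of $K$ entered our argument only through Lemma \ref{lem:curves}. The following example shows how that lemma breaks down over a finite field.

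\begin{eg}
Let $q\ge5$ be a prime, and let $\A$ consist of the $q^2$ lines $y=ax+b$ with $a,b\in\mathbb F_q$. Their slopes are not distinct, but their lifts still give $q^2$ distinct points of the $(y,p)$-plane. The polynomial
\[
G=y^q-y-(x^q-x)\,p
\]
is irreducible, with $e=q$ and $f=1$. It vanishes at all these points, because $(ax+b)^q-(ax+b)=a(x^q-x)$. Moreover $DG=0$.

Here $\sum_i\mu_i=\sum_i\mu_i^2=q^2$. This exceeds $e(2f+1)=3q$, so (a) fails. The dual points lie on $q$ lines, with $q$ points on each, and B\'ezout's theorem gives $\gamma(\A)=q$. So (b) fails as well. Accordingly, $\A$ has $q^3$ incidences with the $q^2$ points of $\mathbb F_q^2$, which violates \eqref{eq:ST} for large $q$.
\end{eg}

In characteristic zero, Theorem \ref{thm:main} and \cite{BST} place both $c(\mathbb R)$ and $c(\mathbb C)$ between about $1.27$ and $1.924$. We have no reason to believe that our bound is sharp, and we do not know whether the two constants are equal.

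\end{document}
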